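# Optimal fine-scale structures against buckling for a small compressive load

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the problem of transmitting a small compressive force over a given distance with as little elastic material as possible. Shape and topology are free, but the structure must not buckle. In terms of the nondimensional force $f$, a solid column needs a volume of order $f^{1/2}$, a tube $f^{2/3}$, and the best hierarchical designs proposed so far $f\exp(C\sqrt{\log(1/f)})$. We prove that in three-dimensional elasticity the minimal volume scales like
$$f\,\frac{\log(1/f)}{\log\log(1/f)}.$$
The lower bound holds for arbitrary shapes and arbitrary prestress. The upper bound is attained without prestress by a prism whose cross-section is a hierarchy of lightly braced trusses. We also show that the largest buckling strength of a periodic material of relative density $\theta$ scales like $\theta\log\log(1/\theta)/\log(1/\theta)$.

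## 1 Introduction

This article determines, up to a constant factor, the least amount of material that can carry a given small compressive force without buckling. The question was raised in this generality by Farr and Mao [9]. Our construction shares the use of light cross trusses with the one that Potthoff and Wirth [19], building on [6, 15], used for compliance minimization. There, a uniaxial load is transmitted almost like a scalar flux, and what the scalar picture misses, the balance of torque, can be restored by light cross trusses in a hierarchy of elementary cells. Buckling is a failure of torque balance in the slightly tilted structure. Our main task is to show that light cross trusses can prevent it at all wavelengths at once, and that no other design does better.

### 1.1 Motivation

Linearized compliance does not distinguish tension from compression. This applies to the scaling laws in [15, 19] and to the theory of optimal structures of vanishing mass [3, 4]. For light structures, however, the sign of the load matters greatly. Write $f=F/(YL^2)$ for a force $F$ acting over a distance $L$ in a material of modulus $Y$, and measure volumes in units of $L^3$. A cable needs a volume proportional to $f$. A solid column needs $f^{1/2}$, and optimizing its profile as in Keller's strongest column [14] only improves the constant. A thin-walled tube reaches $f^{2/3}$ before its wall buckles.

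Structural hierarchy improves the exponent further [16]. The space frames of [9, 20] with $G$ generations need a volume of order $f^{(G+1)/(G+2)}$, with a constant that grows with $G$. By optimizing the number of generations in a hierarchy of shells, Farr [8] arrived at
$$f\exp\Big(2\sqrt{\log 3\,\log(1/f)}\Big),$$
which is the best scaling we know of. These calculations use beam and shell models and treat the buckling modes separately. Farr and Mao [9] ask for the optimum among all geometries, conjecture that it is hierarchical, and point to the lack of mathematical tools for the question. To our knowledge, no lower bound beyond the elementary one of order $f$ was available. In particular, it was open whether compression is intrinsically more expensive than tension.

The situation for cellular materials is similar. Their buckling strength has been optimized numerically [2, 22], and lattices of hierarchical struts are predicted to reach the order $\theta^{(G+2)/(G+1)}$ at relative density $\theta$ [9]. We are not aware of an ansatz-free bound that improves on the order $\theta$.

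### 1.2 Problem formulation and main result

A *structure* is a compact set $\mathcal O\subset[0,L]^3$. It is loaded through the two boundary planes of the slab $S=\mathbb R^2\times(0,L)$. The material is homogeneous, and its elasticity tensor satisfies
$$c_0Y|A|^2\le \mathbb CA:A\le Y|A|^2\qquad\text{for all }A\in\mathbb R^{3\times3}_{\rm sym}$$
with a fixed $c_0>0$. The stresses that transmit the total compressive force $F>0$ form the set
$$\Sigma^F(\mathcal O)=\Big\{\sigma\in L^2(S;\mathbb R^{3\times 3}_{\rm sym})\ \Big|\ \operatorname{div}\sigma=0\text{ in }S,\ \ \sigma=0\text{ on }S\setminus\mathcal O,\ \ \int_S\sigma_{33}\,dx=-FL\Big\}.$$
We call $\sigma$ *stable* in an open set $D$ if
$$Q(u):=\int_{\mathcal O}\mathbb Ce(u):e(u)+\sigma:(\nabla u^T\nabla u)\,dx\ \ge\ 0\qquad\text{for all }u\in C_c^\infty(D;\mathbb R^3),\tag{1.1}$$
where $e(u)=\frac12(\nabla u+\nabla u^T)$. This is the classical second variation criterion for buckling. See [11, 12] for its relation to nonlinear elasticity and to Korn constants. Unless stated otherwise $D=S$, which corresponds to clamped ends. We study
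$$V(F)=\inf\{|\mathcal O|\ :\ \Sigma^F(\mathcal O)\text{ contains a stable stress}\}$$
and abbreviate
$$\Lambda(t)=\frac{\log(1/t)}{\log\log(1/t)},$$
a decreasing function of $t\in(0,e^{-e})$. We write $a\lesssim b$ if $a\le Cb$, where $C$ depends only on $c_0$ unless further dependencies are named. If also $b\lesssim a$, we write $a\sim b$.

**Theorem 1 (Scaling law for the lightest stable column).** *There is $f_0>0$, depending only on $c_0$, such that*
$$V(F)\sim L^3f\,\Lambda(f)\qquad\text{for }f=\frac F{YL^2}\le f_0 .$$
*The upper bound is achieved by a prism $\omega\times[0,L]$ carrying the uniform stress $-\frac F{|\omega|}e_3\otimes e_3$, where $\omega$ is a finite union of parallelograms. This prism is also stable with hinged ends, that is, $Q(u)\ge0$ for all smooth $u$ with $u_1=u_2=0$ on $\partial S$.*

The result combines with the usual design criteria. Let $\operatorname{comp}(\sigma)=\frac12\int\mathbb C^{-1}\sigma:\sigma\,dx$.

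**Corollary 2 (Yield stress and compliance).** *Let $f\le f_0$, and let $\eta>0$ be such that $f/\eta\le f_0$.*

*(a) The infimal volume under the additional constraint $|\sigma|\le\eta Y$ is comparable to $L^3f\max\{\eta^{-1},\Lambda(f)\}$.*

*(b) If $\alpha,\beta>0$ and $\eta=\sqrt{\beta/(\alpha Y)}$, the infimum of $\alpha\operatorname{comp}(\sigma)+\beta|\mathcal O|$ over all $\mathcal O$ and all stable $\sigma\in\Sigma^F(\mathcal O)$ is comparable to $\beta L^3f\max\{\eta^{-1},\Lambda(f)\}$.*

For cellular materials, fix a diagonal matrix $\hat\sigma$ with at least one negative entry. Consider closed $\mathbb Z^3$-periodic sets $\mathcal O$ of volume fraction at most $\theta$, and periodic symmetric divergence-free fields $\sigma\in L^2_{\rm loc}$ that vanish outside $\mathcal O$. Let $P_{\hat\sigma}(\theta)$ be the supremum of all $P\ge0$ for which some such $\sigma$ has average $P\hat\sigma$ and is stable in $\mathbb R^3$. As in [10], perturbations of all wavelengths are admitted.

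**Theorem 3 (Scaling law for the buckling strength of cellular materials).** *For small $\theta$ we have $P_{\hat\sigma}(\theta)\sim Y\theta/\Lambda(\theta)$, with constants depending on $c_0$ and $\hat\sigma$. For $\hat\sigma=-e_3\otimes e_3$ this order is achieved by a honeycomb $\omega\times\mathbb R$ under uniform stress.*

**Origin of the scaling.** The following heuristic guides both proofs. Suppose the material works at strain $\delta$, so that the volume is $f/\delta$. No member can be more slender than a power of $\delta$ allows, so one level of hierarchy lowers the density by at most a power of $\delta$. Hence about $\log(1/f)/\log(1/\delta)$ levels are needed. Each level must have a shear stiffness comparable to the compressive stress it carries, and the corresponding bracing consumes a fraction $\delta$ of the material. In contrast to [19], these contributions do not decay from level to level. One can therefore afford about $1/\delta$ levels, which gives $1/\delta\sim\Lambda(f)$.

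**Remark 4 (Prestress).** The set $\Sigma^F(\mathcal O)$ contains all equilibrated stresses, so the lower bound also covers stayed columns and tensegrities. The uniform stress in a prism is the linearly elastic response to a uniform end pressure. Theorem 1 thus remains true if residual stresses are forbidden. The same holds for the uniaxial case of Theorem 3, while our construction for general $\hat\sigma$ may use residual stress.

**Remark 5 (Scope).** The force enters through the end planes. As in [8], we do not count fittings that would concentrate it in two points. Our constants are far from optimal, and we do not describe all near-optimal shapes.

## 2 Model description and relation to a plate problem

This section removes the parameters $L$ and $Y$, records two consequences of stability, and reduces the stability of a prism to an inequality on its cross-section.

### 2.1 Nondimensionalization

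Replacing $\mathcal O$ by $\mathcal O/L$, $\sigma$ by $\sigma(L\,\cdot)/Y$ and $\mathbb C$ by $\mathbb C/Y$ preserves stability. It divides volumes by $L^3$ and compliances by $YL^3$, and it turns $F$ into $f$. We therefore take $L=Y=1$ and $F=f$ from now on.

### 2.2 Stable stresses

Let $\chi$ denote the characteristic function of $\mathcal O$. Testing $\operatorname{div}\sigma=0$ with fields $\varphi(x_3)e_3$ shows that every $\sigma\in\Sigma^f(\mathcal O)$ satisfies
$$\int_{\mathbb R^2}\sigma_{33}(x_1,x_2,t)\,dx_1dx_2=-f\qquad\text{for almost every }t\in(0,1).\tag{2.1}$$

**Lemma 6 (Stress bounds).** *If $\sigma$ is stable in $D$, then $\sigma\ge-\chi I$ and $|\sigma|\le\operatorname{tr}\sigma+5\chi$ almost everywhere in $D$. If $\sigma\in\Sigma^f(\mathcal O)$ is stable, then*
$$\int_{\{1/4<x_3<3/4\}}|\sigma|\,dx\lesssim|\mathcal O|.$$

*Proof.* Let $\zeta\in C_c^\infty(D)$ and $|\xi|=1$. Insert the real and imaginary parts of $k^{-1}\zeta e^{\mathrm ik\xi\cdot x}e_1$ into (1.1), add, and let $k\to\infty$. This gives $\int\zeta^2(\chi+\xi\cdot\sigma\xi)\ge0$. Hence $\sigma+\chi I\ge0$, and $|\sigma|\le\operatorname{tr}(\sigma+\chi I)+\sqrt3\chi$.

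For $\sigma\in\Sigma^f(\mathcal O)$ it follows that $\int|\sigma_{33}|\le\int(\sigma_{33}+2\chi)\le2|\mathcal O|$. Fix a nonnegative $\varphi\in C_c^\infty(0,1)$ equal to one on $[\frac14,\frac34]$, and regard it as a function of $x_3$. Testing equilibrium with $(\varphi x_1,\ \varphi x_2,\ -\frac12\varphi'\,(x_1^2+x_2^2))$, whose symmetric gradient is diagonal, yields
$$\int\varphi\,(\sigma_{11}+\sigma_{22})=\frac12\int\varphi''\,(x_1^2+x_2^2)\,\sigma_{33}\lesssim|\mathcal O|.$$
Thus $\int\varphi|\sigma|\le\int\varphi(\operatorname{tr}\sigma+5\chi)\lesssim|\mathcal O|$. ∎

### 2.3 The relation between prisms and plates

For $k>0$, $v\in C_c^\infty(\mathbb R^2;\mathbb R^2)$ and $w\in C_c^\infty(\mathbb R^2)$ put
$$\mathcal E=|e(v)|^2+|\nabla w-kv|^2+k^2w^2 .$$
This is the energy density of a Reissner–Mindlin plate on an elastic foundation. We call a closed set $\omega\subset\mathbb R^2$ *$(K,k)$-stiff* if
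$$k^2\int_\omega|v|^2\le K\int_\omega\mathcal E\qquad\text{for all such }v,w .$$
In that case $\lambda\omega$ is $(K,k/\lambda)$-stiff for every $\lambda>0$.

**Lemma 7 (Reduction to the cross-section).** *Let $K\ge1$. The inequality*
$$\int_{\mathcal O}|\partial_3u|^2\le3K\int_{\mathcal O}|e(u)|^2$$
*holds in each of the following cases.*

*(a) $\mathcal O=\omega\times[0,1]$, where $\omega$ is compact and $(K,k)$-stiff for all $k\ge\pi$, and $u$ is smooth with $u_1=u_2=0$ on $\partial S$.*

*(b) $\mathcal O=\omega\times\mathbb R$, where $\omega$ is $(K,k)$-stiff for all $k>0$, and $u\in C_c^\infty(\mathbb R^3;\mathbb R^3)$.*

*Proof.* In case (a), expand $(u_1,u_2)=\sum_k v_k\sin kx_3$ and $u_3=-\sum_k w_k\cos kx_3$ with $k\in\pi\mathbb N_0$. The mode $k=0$ does not contribute to $\partial_3u$. Up to a common factor, a mode $k>0$ contributes
$$\int_\omega k^2|v_k|^2+k^2w_k^2\qquad\text{and}\qquad\int_\omega|e(v_k)|^2+\tfrac12|\nabla w_k-kv_k|^2+k^2w_k^2$$
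to $\int|\partial_3u|^2$ and $\int|e(u)|^2$, respectively. The claim follows. In case (b), take the Fourier transform in $x_3$ and argue in the same way with the real and imaginary parts of $v=(\hat u_1,\hat u_2)$ and $w=\mathrm i\operatorname{sign}(k)\hat u_3$. ∎

## 3 Lower bounds

The lower bounds on the volume in Theorems 1 and 3 both follow from one local statement.

**Proposition 8 (Volume of a stable structure).** *Let $D\subset\mathbb R^3$ be open, let $\vartheta\in C_c^\infty(D;[0,1])$, and let $\mathcal O\subset\mathbb R^3$ be compact. Let $\sigma\in L^1(D;\mathbb R^{3\times3}_{\rm sym})$ vanish outside $\mathcal O$ and be divergence-free and stable in $D$. Suppose that for a unit vector $\xi$ and some $K\ge2$,*
$$0<M:=|\mathcal O|+\int_D|\sigma|\ \le\ -K\int_D\vartheta^2\,\xi\cdot\sigma\xi .$$
*Then $\log(1/|\mathcal O|)\lesssim K\log K$, with a constant depending only on $\|\nabla\vartheta\|_\infty$. In particular, $K\gtrsim\Lambda(t)$ whenever $|\mathcal O|\le t<e^{-e}$.*

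The proof has three parts.

1. A set of small volume can be squeezed by a map that is close to the identity and almost nonexpanding.
2. By stability, each squeezing lowers a weighted Dirichlet energy of the coordinate functions by an amount of order $M/K$. Here elasticity is reduced to scalar conduction problems.
3. This energy starts at $3M$, so only about $K$ squeezings at successively larger scales are possible.

The first part is in the spirit of the width functions of [1] and of the degeneracy of concentrated stresses [4, 7], though we use no result from these works. Until Proposition 8 is proved, we extend $\sigma$ by zero and set $\mu=\chi+|\sigma|$, so that $\int\mu=M$. Constants may depend on $\|\nabla\vartheta\|_\infty$, but not on $K$ or on the parameter $\kappa$ below.

### 3.1 Squeezing a set of small volume

We begin with a convex potential. Its construction combines the Brenier map, used as a test field for divergence-free tensors by Serre [21], with an obstacle problem, used to generate optimal microstructures by Liu, James and Leo [17].

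**Lemma 9 (Convex potential).** *Let $E\subset\mathbb R^3$ be bounded and open, with the volume of a ball $B_R$, $R>0$. There is a convex $R$-Lipschitz function $\phi:\mathbb R^3\to\mathbb R$ with $\Delta\phi=1$ in $E$.*

*Proof.* By the theorems of Brenier [5] and McCann [18], there is a convex function $\phi_0$ whose gradient transports Lebesgue measure on $E$ to that on $B_R$, and whose Alexandrov Hessian has determinant one almost everywhere in $E$. Replacing $\phi_0$ by the supremum of its affine minorants with slope in $\overline{B_R}$, we may assume that it is $R$-Lipschitz on $\mathbb R^3$. The inequality of arithmetic and geometric means gives $\Delta\phi_0\ge3$ in $E$ in the sense of distributions.

Let $\mathcal S$ be the set of continuous functions $\psi\ge\phi_0$ with $\Delta\psi\le1$ on $\mathbb R^3$, and let $\phi$ be its pointwise infimum. The set is nonempty, since it contains the convolution of $\phi_0$ with a sufficiently wide even mollifier. For $\psi\in\mathcal S$ and $y\in\mathbb R^3$, it also contains
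$$\psi(\cdot+y)+R|y|\qquad\text{and}\qquad\tfrac12\big(\psi(\cdot+y)+\psi(\cdot-y)\big).$$
The first property shows that $\phi$ is $R$-Lipschitz. The mean value inequality for the superharmonic functions $\psi-|x|^2/6$ passes to the infimum, so $\phi\in\mathcal S$. The second property, applied to $\phi$, then shows that $\phi$ is convex.

In $E$ we have $\phi-\phi_0\ge0$ and $\Delta(\phi-\phi_0)\le-2$. The mean value inequality forces $\phi>\phi_0$ there. On a small ball around a point of $E$, replace $\phi$ by the solution of $\Delta\psi=1$ with the same boundary values. The resulting function is at most $\phi$, and it belongs to $\mathcal S$ if the ball is small enough. It therefore equals $\phi$. ∎

To localize we use Whitney partitions [13, §1.4]. Let $U$ be bounded and open, $d=\operatorname{dist}(\cdot,\mathbb R^3\setminus U)$, and $0<\lambda\le\frac14$. There are balls $B_i=B(x_i,\lambda d(x_i))$, locally finite in $U$, and functions $\eta_i\in C_c^\infty(B_i)$ such that
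$$\sum_i\eta_i^2=1\ \text{ on }U,\qquad|\nabla\eta_i|\lesssim\frac1{\lambda d(x_i)},\qquad\sum_i\mathbf 1_{B_i}\lesssim1,\tag{3.1}$$
with absolute constants. Note that $d\sim d(x_i)$ on $B_i$.

**Lemma 10 (Squeezing field).** *Let $0<\kappa\le\frac14$, and let $U\neq\emptyset$ be bounded and open. Let $U^+$ be the union of all open balls $B$ with $|B\cap U|>\kappa^9|B|$, and let $d,d^+$ be the distances to the complements of $U,U^+$. Then $U^+$ is bounded,*
$$|U^+|\le27\kappa^{-9}|U|,\qquad\text{and}\qquad d\le\kappa^3d^+ .$$
*Moreover, there are smooth fields $g:U\to\mathbb R^3$ and $H:U\to\mathbb R^{3\times3}_{\rm sym}$ with*
$$H\ge0,\qquad\operatorname{tr}H=1,\qquad|\nabla H|\lesssim\frac1d,\qquad|\nabla g-H|\lesssim\kappa^3,\qquad|g|\lesssim\kappa^3d^+ .$$

*Proof.* The balls in question meet $U$ and have bounded radii. The volume estimate is Vitali's covering lemma. For $x\in U$, every ball $B(x,r)$ with $r<\kappa^{-3}d(x)$ is one of these balls, so $d\le\kappa^3d^+$.

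Take the partition (3.1) of $U^+$ with $\lambda=\frac14$, and set $E_i=U\cap B(x_i,2d^+(x_i))$. The latter ball is not contained in $U^+$, so $E_i$ fills at most the fraction $\kappa^9$ of it. Discard the indices with $E_i=\emptyset$. For the others, Lemma 9 provides convex functions $\phi_i$ with $\Delta\phi_i=1$ in $E_i$ and $|\nabla\phi_i|\le2\kappa^3d^+(x_i)$. On $U$ define
$$g=\sum_i\eta_i^2\,\nabla\phi_i,\qquad H=\sum_i\eta_i^2\,\nabla^2\phi_i .$$
All claims except the bound on $\nabla H$ follow directly from (3.1). If $x\in U\cap B_i$, then $B(x,d(x))\subset E_i$, and on this ball $\nabla^2\phi_i$ is harmonic and bounded by one. Hence $|\nabla^3\phi_i(x)|\lesssim1/d(x)$. Since also $|\nabla\eta_i|\lesssim1/d^+\le1/d$, the proof is complete. ∎

### 3.2 A bending estimate

We now test stability with a Kirchhoff–Love displacement. The role of the distance to the midsurface is played by the displacement that the previous squeezings have produced.

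**Lemma 11 (Bending estimate).** *In the setting of Proposition 8, let $U\supset\mathcal O$ and $H$ be as in Lemma 10, with $d\le1$. Let $X$ be a smooth map from a neighbourhood of $\mathcal O$ to $\mathbb R^3$ such that $|\nabla X|\lesssim1$ and $|X(x)-x|\lesssim\kappa^3d(x)$ on $\mathcal O$. Then*
$$\int\vartheta^2\big(\sigma:H-\xi\cdot\sigma\xi\big)\le\int H:(\nabla X\nabla X^T)\,\mu+C\kappa M .$$

*Proof.* Take the partition (3.1) of $U$ with $\lambda=\kappa$. Fix $i$ and a unit vector $n$, and set
$$\zeta=\vartheta\eta_i,\qquad k=\frac1{\kappa^2d(x_i)},\qquad h(x)=n\cdot(x-X(x)),\qquad p=\nabla X^Tn=n-\nabla h .$$
Only the values of $h$ near $\mathcal O$ matter, so we may assume that it is smooth on $\mathbb R^3$. On $\mathcal O\cap B_i$ we have $|\nabla\zeta|\lesssim\kappa k$ and $k|h|\lesssim\kappa$. There the field
$$u=\zeta\,e^{\mathrm ik\xi\cdot x}\Big(\frac n{\mathrm ik}-h\,\xi\Big)$$
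satisfies
$$\nabla u=e^{\mathrm ik\xi\cdot x}\big(\zeta G+O(\kappa)\big),\qquad G=n\otimes\xi-\xi\otimes\nabla h=(n\otimes\xi-\xi\otimes n)+\xi\otimes p .$$
The symmetric part of $G$ has norm at most $|p|$. Expanding $G^TG$ gives
$$\sigma:(G^TG)=\xi\cdot\sigma\xi-n\cdot\sigma n+p\cdot\sigma p+2\big(n-(n\cdot\xi)\xi\big)\cdot\sigma\nabla h .$$
The last term is negligible by equilibrium, since
$$\Big|\int\zeta^2\sigma\nabla h\Big|=\Big|\int2\zeta h\,\sigma\nabla\zeta\Big|\lesssim\kappa^2\int_{B_i}\mu .$$
Therefore $Q(\operatorname{Re}u)+Q(\operatorname{Im}u)\ge0$ implies
$$\int\zeta^2\big(n\cdot\sigma n-\xi\cdot\sigma\xi\big)\le\int\zeta^2\,|\nabla X^Tn|^2\mu+C\kappa\int_{B_i}\mu .$$
Let $n$ run through an orthonormal eigenbasis of $H(x_i)$, and add these inequalities with the eigenvalues as weights. The weights are nonnegative and sum to one. Because $|H-H(x_i)|\lesssim\kappa$ on $B_i$, we obtain
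$$\int\zeta^2\big(\sigma:H-\xi\cdot\sigma\xi\big)\le\int\zeta^2\,H:(\nabla X\nabla X^T)\,\mu+C\kappa\int_{B_i}\mu .$$
Now sum over $i$ and use $\vartheta^2\le1$. ∎

### 3.3 Iteration over the scales

*Proof of Proposition 8.* Let $J=\lceil8K\rceil$ and $\kappa=c/K$, where the small constant $c$ is chosen below. Since $M>0$, we have $|\mathcal O|>0$. Pick a bounded open set $U_0\supset\mathcal O$ with $|U_0|\le2|\mathcal O|$, and put $U_{j+1}=U_j^+$. Let $d_j$, $g_j$ and $H_j$ be the objects that Lemma 10 associates with $U_j$. We assume that $d_J\le1$ everywhere and derive a contradiction.

*Step 1.* On $U_0$ define
$$X_0(x)=x,\qquad X_{j+1}=X_j-g_j\circ X_j .$$
Let $C_1$ be the constant in $|g_j|\le C_1\kappa^3d_{j+1}$, and take $c$ so small that $2C_1\kappa^3\le\frac12$. We claim that the maps are well defined and
$$|X_j(x)-x|\le2C_1\kappa^3d_j(x).\tag{3.2}$$
Indeed, if (3.2) holds for $j$, then $|X_j(x)-x|\le d_j(x)/2$. Hence $X_j(x)\in U_j$ and
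$$|X_{j+1}(x)-x|\le2C_1\kappa^6d_{j+1}(x)+\tfrac32C_1\kappa^3d_{j+1}(x)\le2C_1\kappa^3d_{j+1}(x).$$

*Step 2.* By (3.2) and Lemma 10,
$$\nabla X_{j+1}(x)=\big(I-H_j(x)+O(\kappa^3)\big)\nabla X_j(x).$$
From $0\le H_j\le I$ we get $(I-H_j)^2\le I-H_j$, and so
$$|\nabla X_{j+1}|^2\le(1+C\kappa^3)|\nabla X_j|^2-H_j:(\nabla X_j\nabla X_j^T).\tag{3.3}$$
For small $c$ this gives $|\nabla X_j|^2\le3(1+C\kappa^3)^J\le6$ for all $j\le J$.

*Step 3.* Let $j<J$. Equilibrium and $|g_j|\lesssim\kappa^3$ imply
$$\int\vartheta^2\sigma:H_j=\int\vartheta^2\sigma:\nabla g_j+O(\kappa^3M)=-\int g_j\cdot\sigma\nabla(\vartheta^2)+O(\kappa^3M)=O(\kappa^3M).$$
Lemma 11 and the hypothesis on $K$ therefore yield
$$\int H_j:(\nabla X_j\nabla X_j^T)\,\mu\ge\frac MK-C\kappa M .$$
Set $T_j=\int|\nabla X_j|^2\mu$. If $c$ is small enough, (3.3) gives $T_{j+1}\le T_j-M/(2K)$. Since $T_0=3M$, we find $T_J<0$, which is impossible.

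Consequently $U_J$ contains a unit ball, and
$$1\le|U_J|\le2\,(27\kappa^{-9})^J\,|\mathcal O| .$$
Taking logarithms proves the first claim. For the second, either $K\ge\log(1/t)\ge\Lambda(t)$, or $\log(1/t)\lesssim K\log K\le K\log\log(1/t)$. ∎

### 3.4 Columns and cellular materials

*Proof of the lower bound in Theorem 1.* Let $\sigma\in\Sigma^f(\mathcal O)$ be stable. We may assume $|\mathcal O|\le\sqrt f$, since $\sqrt f\gtrsim f\Lambda(f)$. Take $D=\mathbb R^2\times(\frac14,\frac34)$ and $\xi=e_3$. Fix a cutoff $\vartheta$ whose restriction to $[0,1]^3$ is a nonzero function of $x_3$ alone. By (2.1) and Lemma 6,
$$f\sim-\int\vartheta^2\sigma_{33}\le M\lesssim|\mathcal O| .$$
Proposition 8 thus applies with $K\sim|\mathcal O|/f$. It gives $|\mathcal O|/f\gtrsim\Lambda(\sqrt f)\sim\Lambda(f)$. ∎

*Proof of $P_{\hat\sigma}(\theta)\lesssim\theta/\Lambda(\theta)$ in Theorem 3.* Let $\sigma$ be stable with average $P\hat\sigma$, where $P>0$, and choose a unit vector $\xi$ with $\xi\cdot\hat\sigma\xi<0$. Take $D=(-1,1)^3$ and a fixed $\vartheta\in C_c^\infty(D;[0,1])$ with $\sum_{y\in\mathbb Z^3}\vartheta^2(\cdot+y)=1$. Then $\int\vartheta^2\sigma=P\hat\sigma$. Integrating the pointwise bounds of Lemma 6 gives first $P\lesssim\theta$ and then $\int_D|\sigma|\lesssim\theta$. Proposition 8 applies to $\mathcal O\cap\overline D$ with $K\sim\theta/P$. It gives $\theta/P\gtrsim\Lambda(8\theta)\sim\Lambda(\theta)$. ∎

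## 4 Upper bounds

In view of Lemma 7, it suffices to construct planar sets.

**Proposition 12 (Stiff cross-sections).** *For every sufficiently small $A>0$ there are $K\lesssim\Lambda(A)$ and*

*(a) a finite union of closed parallelograms $\omega\subset[0,1]^2$ of area $A$ that is $(K,k)$-stiff for all $k\ge\pi$;*

*(b) a closed $\mathbb Z^2$-periodic set of area fraction between $cA$ and $A$ that is $(K,k)$-stiff for all $k>0$.*

The construction depends on a large integer $b$ divisible by $8$. All constants below are independent of $b$. We set
$$\rho=\frac2b,\qquad N=\rho^{-8},\qquad\ell_j=b^{-j},$$
and we use the vectors
$$\tau_1=(1,0),\qquad\tau_2=(0,1),\qquad\tau_3=(1,-1),\qquad z=(1,1).$$
An *edge of level $j$* is a segment $[p,p+\ell_j\tau_i]$ with $p\in\ell_j\mathbb Z^2$. For $j=0$ we allow any $p\in\ell_1\mathbb Z^2$. A *rigid motion* is an affine planar field $r$ with $e(r)=0$, and $\operatorname{avg}$ denotes an integral mean.

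### 4.1 The cross-section

**Elementary cell construction.** Define nested sets, symmetric about the origin, by
$$I_0=[-\tfrac18,\tfrac18],\qquad I_t=\tfrac1b\big(\{-1,1\}+I_{t-1}\big),\qquad\text{so that }|I_t|=\tfrac14\rho^t .$$
The *bundle of depth $t$* over an edge $\gamma$ of level $j$ is
$$B_t(\gamma)=\gamma+\ell_jI_t\,z .$$
It consists of straight fibres parallel to $\gamma$, and its area is comparable to $\ell_j^2\rho^t$. The bundle $B_0(\gamma)$ is a solid parallelogram.

The two segments $\gamma\pm\ell_{j+1}z$ are the *chords* of $\gamma$. They consist of $2b$ edges of level $j+1$, and for $t\ge1$,
$$B_t(\gamma)=\bigcup_{\gamma'\text{ chord edge}}B_{t-1}(\gamma').\tag{4.1}$$
Consider all closed squares of the grid $\ell_{j+1}\mathbb Z^2$ that meet the parallelogram $\gamma+[-\ell_{j+1},\ell_{j+1}]z$. Their sides and their diagonals in direction $\tau_3$ form a truss $T(\gamma)$, our elementary cell. It has at most $C_Tb$ edges, for an absolute constant $C_T$, and it contains the chord edges. We call its other edges *braces*. They correspond to the cross trusses of [19].

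**Assembly of the levels.** A *member* is an edge with a label $(n,m)$, where $0\le n\le N$ and $0\le m\le8$ are integers. Its *depth* is $n+m$. Members of depth zero are *terminal*. We start from a locally finite family of edges of level $0$, the *roots*, all with the same label $(n_0,0)$. Each nonterminal member $\gamma$ proposes labels for the edges of $T(\gamma)$ as follows.

| label of $\gamma$ | chord edges | braces |
|---|---|---|
| $(n,0)$ with $n\ge1$ | $(n-1,0)$ | $(n-1,8)$ |
| $(n,m)$ with $m\ge1$ | $(n,m-1)$ | $(n,m-1)$ |

The members of the next level are the edges that receive a proposal. Each keeps one proposal of smallest depth, and the member that made this proposal is its *parent*. If the roots are periodic, we break ties periodically.

The first rule makes a brace $N$ times lighter than a chord edge. The second rule ensures termination: under both rules $9n+m$ decreases, so there are finitely many levels. We define
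$$\omega=\bigcup_{\gamma\text{ terminal}}B_0(\gamma).$$
By (4.1), the nesting of the $I_t$, and induction from the finest level, $B_t(\gamma)\subset\omega$ for every member of depth $t$. In particular, if $t\ge1$, then
$$B_{t-1}(\gamma')\subset\omega\ \text{ for all chord edges }\gamma'\text{ of }\gamma,\qquad B_{t+7}(\gamma')\subset\omega\ \text{ for all }\gamma'\in T(\gamma).\tag{4.2}$$

For a member $\gamma$ of level $j$ and depth $t$, let $a_\gamma=\ell_j^2\rho^t$. Let $\omega_\gamma$ be the union of the sets $B_0(\gamma^*)$ over its terminal descendants $\gamma^*$, where a member counts among its own descendants. Let $W_\gamma$ be the disc of radius $10\ell_j$ about the midpoint of $\gamma$. It contains the bundles and discs of all edges in $T(\gamma)$, and hence $\omega_\gamma$. On each level $j\ge1$ these discs have bounded overlap, because the members are distinct lattice edges.

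**Excess area.** The braces increase the area only by a bounded factor.

**Lemma 13 (Area bound).** *Every member $\gamma$ satisfies $\sum_{\gamma^*}|B_0(\gamma^*)|\lesssim a_\gamma$, where the sum runs over its terminal descendants.*

*Proof.* A child $\gamma'$ of depth $t-1$ has $a_{\gamma'}=a_\gamma/(2b)$, and a child of depth $t+7$ has $a_{\gamma'}=a_\gamma/(2bN)$. Induction on $9n+m$ therefore gives
$$\sum_{\gamma^*}a_{\gamma^*}\le C_T^{\,m}\Big(1+\frac{C_T^9}N\Big)^n\,a_\gamma$$
for a member with label $(n,m)$. Now use $m\le8$ and $n\le N$. ∎

### 4.2 Inplane rigidity

Fix $v\in C_c^\infty(\mathbb R^2;\mathbb R^2)$, and define the nodal values
$$v_{j,t}(p)=\operatorname*{avg}_{y\in I_t}v(p+\ell_jyz).$$
Since $I_t$ is symmetric, this average reproduces affine fields. For $t\ge1$,
$$v_{j,t}(p)=\tfrac12\big(v_{j+1,t-1}(p+\ell_{j+1}z)+v_{j+1,t-1}(p-\ell_{j+1}z)\big).\tag{4.3}$$

**Lemma 14 (Bundle estimates).** *Let $\gamma$ be an edge of level $j$ with direction $\tau$ and endpoints $p,q$, in either order. For all $t\ge0$,*
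$$|(v_{j,t}(q)-v_{j,t}(p))\cdot\tau|^2\lesssim\rho^{-t}\int_{B_t(\gamma)}|e(v)|^2,\tag{4.4}$$
$$|v_{j,t+8}(p)-v_{j,t}(p)|^2\lesssim N\int_{B_t(\gamma)}|e(v)|^2.\tag{4.5}$$

*Proof.* For (4.4), integrate $\tau\cdot e(v)\tau$ along the fibres and apply Jensen's inequality.

Up to scaling, $B_0(\gamma)$ has one of three shapes. Korn's inequality and the trace theorem give a rigid motion $r$ with
$$\ell_j^{-2}\int_{B_0(\gamma)}|v-r|^2+\sum_{x\in\{p,q\}}\operatorname*{avg}_{y\in I_0}|(v-r)(x+\ell_jyz)|^2\lesssim\int_{B_0(\gamma)}|e(v)|^2 .\tag{4.6}$$
Both averages in (4.5) reproduce $r$, and $I_8\subset I_0$ has measure $|I_0|/N$. This proves (4.5) for $t=0$. The general case follows by induction from (4.1), (4.3) and the convexity of $|\cdot|^2$, with the same constant. ∎

For a member $\gamma$ of level $j$ and depth $t$, let $r_\gamma$ be the rigid motion that best fits $v_{j,t}$ at the two endpoints of $\gamma$ in the least squares sense. Two points determine a planar rigid motion, so every rigid motion $r$ satisfies
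$$\sup_{W_\gamma}|r_\gamma-r|\lesssim\max_{p\text{ endpoint of }\gamma}|v_{j,t}(p)-r(p)| .\tag{4.7}$$
We abbreviate $E_\gamma=\int_{\omega\cap W_\gamma}|e(v)|^2$.

**Lemma 15 (Rigidity of a member).** *Every member $\gamma$ of level $j$ satisfies*
$$\int_{\omega_\gamma}|v-r_\gamma|^2\lesssim b^3N\ell_j^2E_\gamma.\tag{4.8}$$
*If its depth is $t\ge1$, then at every node $p$ of $T(\gamma)$,*
$$a_\gamma\,|v_{j+1,t+7}(p)-r_\gamma(p)|^2\lesssim b^3N\ell_j^2E_\gamma.\tag{4.9}$$

*Proof.* *Step 1.* We first treat a single cell. Let $t\ge1$, and write $\bar v=v_{j+1,t+7}$ and $\epsilon^2=\rho^{-t-7}E_\gamma$. By (4.2) and (4.4), the nodal displacement $\bar v$ changes the length of each edge of $T(\gamma)$, to first order, by at most $C\epsilon$.

A square with one diagonal is infinitesimally rigid. At the corners of each square, $\bar v$ is therefore within $C\epsilon$ of a rigid motion. The motions of two squares with a common side differ by at most $C\epsilon$ on that side, hence by at most $Cb\epsilon$ on $W_\gamma$. Any two squares of the cell are joined by a chain of $O(b)$ squares with common sides. So there is one rigid motion $r$ with $|\bar v-r|\lesssim b^2\epsilon$ at all nodes. Note that
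$$a_\gamma b^4\epsilon^2=2b^3N\ell_j^2E_\gamma\qquad\text{and}\qquad NE_\gamma\le b^4\epsilon^2 .$$

By (4.5), we also have $|v_{j+1,t-1}-r|\lesssim b^2\epsilon$ at the endpoints of all chord edges and of all children of depth $t-1$. Now (4.3) and (4.7) give $|r_\gamma-r|\lesssim b^2\epsilon$ on $W_\gamma$, which proves (4.9). Likewise, (4.7) gives $|r_{\gamma'}-r|\lesssim b^2\epsilon$ on $W_{\gamma'}$ for every child $\gamma'$, whether its depth is $t-1$ or $t+7$. Thus
$$a_\gamma\sup_{W_{\gamma'}}|r_{\gamma'}-r_\gamma|^2\lesssim b^3N\ell_j^2E_\gamma .\tag{4.10}$$

*Step 2.* We now sum over the levels. For a terminal descendant $\gamma^*$ with line of ancestors $\gamma=\gamma_j,\gamma_{j+1},\dots,\gamma^*$, write
$$v-r_\gamma=(v-r_{\gamma^*})+\sum_i(r_{\gamma_{i+1}}-r_{\gamma_i})\qquad\text{on }B_0(\gamma^*).$$
We take $L^2$ norms on the formal disjoint union of the sets $B_0(\gamma^*)$. By (4.6), (4.7) and bounded overlap on each level, the squared norm of the first term is at most $C\sum_{i\ge j}\ell_i^2E_\gamma$. By Lemma 13 and (4.10), the squared norm of the $i$th summand is at most
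$$C\sum_{\gamma_i}b^3N\ell_i^2E_{\gamma_i}\lesssim b^3N\ell_i^2E_\gamma ,$$
where $\gamma_i$ runs over the descendants of $\gamma$ of level $i$. The triangle inequality and $\sum_{i\ge j}\ell_i\le2\ell_j$ prove (4.8). ∎

### 4.3 Stability at a given wavelength

For each wavelength, the required shear stiffness comes from the braces of a single level.

**Lemma 16 (Stiffness).** *For any family of roots, $\omega$ is $(CN,k)$-stiff for all $k>b^{-2}$.*

*Proof.* Choose $j\ge1$ with $b^{-3}<k\ell_j\le b^{-2}$, and write $\ell=\ell_{j+1}$. Then
$$k\ell\le1,\qquad b^3k^2\ell_j^2\le1,\qquad\ell^{-2}\le b^8k^2\lesssim Nk^2 .\tag{4.11}$$

*Step 1: a single fibre.* Let $\Gamma$ be a segment of length comparable to $\ell$ with direction $\tau\in\{\pm\tau_i\}$. The derivative of $v\cdot\tau$ along $\Gamma$ is controlled by $e(v)$, and that of $w$ equals $kv\cdot\tau+(\nabla w-kv)\cdot\tau$. Hence, for all $x,x',x'+s\tau\in\Gamma$,
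$$|w(x'+s\tau)-w(x')-sk\,v(x)\cdot\tau|^2\lesssim\ell^2\operatorname*{avg}_\Gamma\mathcal E .\tag{4.12}$$
In particular, $w$ differs from an affine function on $\Gamma$ by at most $C\ell(\operatorname{avg}_\Gamma\mathcal E)^{1/2}$. With (4.11) this gives
$$\ell^{-2}\sup_\Gamma w^2\lesssim\ell^{-2}\operatorname*{avg}_\Gamma w^2+\operatorname*{avg}_\Gamma\mathcal E\lesssim N\operatorname*{avg}_\Gamma\mathcal E .\tag{4.13}$$

*Step 2: braces crossing the chords.* Let $\gamma$ be a member of level $j$, depth $t\ge1$ and direction $\tau$. Let $p$ be a node of the chord $\gamma-\ell z$ that is at least five edges away from both ends of the chord. Let $\tau'$ be either of the other two directions. With a suitable sign of $\tau'$ we have
$$z=\nu'\tau'+\nu\tau\qquad\text{with }\nu'\in\{1,2\},\ |\nu|\le2 .$$
For $y\in I_{t+7}$ and $\tilde y\in I_{t-1}$ consider the fibres
$$\Gamma'=p+\ell yz+[-1,2\nu'+1]\,\ell\tau',\qquad\Gamma^-=p+\ell\tilde yz+[-5,5]\,\ell\tau,\qquad\Gamma^+=\Gamma^-+2\ell z .$$
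The segment $p+[0,2\nu']\ell\tau'$ joins the two chords. Its edges, and the next edge beyond either end, therefore belong to $T(\gamma)$. By (4.2), all three fibres lie in $\omega$.

Since $|\tilde y-y|\le\frac14$, the fibre $\Gamma'$ meets $\Gamma^-$ and $\Gamma^+$ in the points
$$x^-=p+\ell yz+(\tilde y-y)\nu'\ell\tau'\qquad\text{and}\qquad x^+=x^-+2\nu'\ell\tau' .$$
Apply (4.12) on $\Gamma'$ between these points, and bound $w(x^\pm)$ by (4.13) on $\Gamma^\pm$. The result is
$$k^2|v(p+\ell yz)\cdot\tau'|^2\lesssim\operatorname*{avg}_{\Gamma'}\mathcal E+N\operatorname*{avg}_{\Gamma^-}\mathcal E+N\operatorname*{avg}_{\Gamma^+}\mathcal E .$$
Now average over $y$ and $\tilde y$. The fibres $\Gamma'$ sweep out an area comparable to $a_\gamma/(bN)$, and the fibres $\Gamma^\pm$ an area comparable to $a_\gamma/b$. So each term carries just one factor $N$. Using both choices of $\tau'$, we obtain
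$$k^2a_\gamma\,|v_{j+1,t+7}(p)|^2\lesssim bN\int_{\omega\cap B(p,20\ell)}\mathcal E .\tag{4.14}$$

*Step 3: a member of level $j$.* The $b-9$ nodes $p$ from Step 2 are equally spaced on a segment of length comparable to $\ell_j$. Hence $\sup_{W_\gamma}|r_\gamma|^2\lesssim\frac1b\sum_p|r_\gamma(p)|^2$. The discs $B(p,20\ell)$ lie in $W_\gamma$ and have bounded overlap. From (4.9), (4.11) and (4.14) we conclude that
$$k^2a_\gamma\sup_{W_\gamma}|r_\gamma|^2\lesssim N\int_{\omega\cap W_\gamma}\mathcal E .$$
Together with Lemma 13, (4.8) and (4.11), this yields
$$k^2\int_{\omega_\gamma}|v|^2\lesssim N\int_{\omega\cap W_\gamma}\mathcal E .$$
These estimates can be summed over all nonterminal members of level $j$, by bounded overlap.

*Step 4: the solid parts.* The rest of $\omega$ is covered by the parallelograms $B_0(\gamma)$ of the terminal members of level at most $j$. Since $8$ divides $b$, each of them is a union of tiles $Z=\gamma'+[0,\ell]z$, where $\gamma'$ is an edge of level $j+1$. Distinct tiles have bounded overlap, and we count each tile once.

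On a tile, Korn's inequality gives a rigid motion $r$ with $\|v-r\|\lesssim\ell\|e(v)\|$, all norms being those of $L^2(Z)$. Let $\varphi\in C_c^\infty(\operatorname{int}Z)$ be a nonnegative bump function of fixed shape, so that $\int\varphi|r|^2\sim\|r\|^2$. Test the identity
$$kr=k(r-v)-(\nabla w-kv)+\nabla w$$
with $\varphi r$, and integrate the last term by parts. This gives
$$k\|r\|\lesssim k\ell\|e(v)\|+\|\nabla w-kv\|+\ell^{-1}\|w\| .$$
By (4.11), $k^2\int_Z|v|^2\lesssim N\int_Z\mathcal E$. Summing over the tiles completes the proof. ∎

### 4.4 Full construction

*Proof of Proposition 12.* Let $b$ be the smallest positive multiple of $8$ with $\rho^N=N^{-N/8}\le A^2$. As $A\to0$ we have $b\to\infty$ and $N\log N\sim\log(1/A)$. Hence $N\sim\Lambda(A)$.

(a) Take a single root. By Lemma 13, and because $\omega$ contains the bundle of the root, $|\omega|\sim\rho^{n_0}$. For $\lambda\in[b^{-2},b^{-1}]$, Lemma 16 shows that $\lambda\omega$ is $(CN,k)$-stiff for all $k>1$. Its diameter is at most $20/b$, so a translate lies in $[0,1]^2$.

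As $\lambda$ varies, the area of $\lambda\omega$ covers the interval $[Cb^{-4}\rho^{n_0},cb^{-2}\rho^{n_0}]$. For large $b$, consecutive intervals with $n_0=0,\dots,N$ overlap, and their union contains $[\rho^N,b^{-3}]$. This range contains $A$ when $A$ is small.

(b) Let $1\le n_0\le N$ and $1\le q\le b/8$. As roots take the edges
$$[p,p+\tau_i]+\frac{4h}b\,z,\qquad p\in\mathbb Z^2,\quad i\in\{1,2\},\quad h\in\{0,\dots,q-1\}.$$
The sets $\frac{4h}b+I_{n_0}$ are disjoint modulo $1$. The root bundles thus form disjoint families of complete horizontal lines in $\omega$, and likewise of vertical lines. With Lemma 13, the area fraction of $\omega$ is comparable to $q\rho^{n_0}$. These numbers range from $\rho^N$ to $\frac14$, with consecutive ratios at most $4$. So we can choose $q$ and $n_0$ such that the area fraction lies in $[cA,A]$.

By Lemma 16, it remains to treat $k\le b^{-2}$. On one of the complete lines, let $g$ be the tangential component of $v$. Integration by parts gives
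$$k^2\int g^2=-k\int g\,(w'-kg)-k\int g'w ,$$
and therefore $k^2\int g^2\lesssim\int\mathcal E$ along the line. The sum of $g^2$ over points at unit spacing is at most $C\int(g^2+g'^2)$. Averaging over the horizontal and the vertical lines yields
$$k^2\rho^{n_0}\sum_p|v_{0,n_0}(p)|^2\lesssim\int_\omega\mathcal E ,$$
where $p$ runs over the endpoints of the roots. By (4.7) and Lemma 13,
$$k^2\sum_{\gamma\text{ root}}\int_{\omega_\gamma}|r_\gamma|^2\lesssim\int_\omega\mathcal E .$$
The discs of the roots overlap at most $Cb$ times, so (4.8) gives
$$k^2\sum_{\gamma\text{ root}}\int_{\omega_\gamma}|v-r_\gamma|^2\lesssim k^2b^4N\int_\omega|e(v)|^2\le N\int_\omega\mathcal E .$$
The sets $\omega_\gamma$ of the roots cover $\omega$, which is therefore $(CN,k)$-stiff. ∎

*Proof of the upper bound in Theorem 1.* Let $\omega$ be as in Proposition 12(a), and set $\mathcal O=\omega\times[0,1]$ and $\sigma=-\frac fA\chi\,e_3\otimes e_3$. Then $\sigma\in\Sigma^f(\mathcal O)$. By Lemma 7(a), every smooth $u$ with $u_1=u_2=0$ on $\partial S$ satisfies
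$$Q(u)\ge c_0\int_{\mathcal O}|e(u)|^2-\frac fA\int_{\mathcal O}|\partial_3u|^2\ge\Big(c_0-C\,\frac{f\Lambda(A)}A\Big)\int_{\mathcal O}|e(u)|^2 .$$
Since $\Lambda$ is decreasing, the right-hand side is nonnegative for every small $A\ge C_2f\Lambda(f)$, provided the constant $C_2$ is large enough. Take $A=C_2f\Lambda(f)$. ∎

*Proof of Corollary 2.* In case (a), the constraint gives $|\mathcal O|\ge f/\eta$. In case (b), the Cauchy–Schwarz inequality gives $\operatorname{comp}(\sigma)\ge f^2/(2|\mathcal O|)$, so the cost is at least $c\beta f/\eta$. Together with Theorem 1, this proves both lower bounds. The upper bounds follow from the preceding construction with $A=f\max\{\eta^{-1},C_2\Lambda(f)\}$. ∎

*Proof of $P_{\hat\sigma}(\theta)\gtrsim\theta/\Lambda(\theta)$ in Theorem 3.* Let $\omega$ be as in Proposition 12(b) with $A=\theta/3$, and let $\theta'\sim\theta$ be its area fraction. For $i=1,2,3$, let $\mathcal O_i$ be the infinite prism over $\omega$ with axis $e_i$. Set
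$$\mathcal O=\bigcup_{i=1}^3\mathcal O_i,\qquad\sigma=\frac P{\theta'}\sum_{i=1}^3\hat\sigma_{ii}\,\mathbf 1_{\mathcal O_i}\,e_i\otimes e_i .$$
The set $\mathcal O$ has volume fraction at most $\theta$, and $\sigma$ is divergence-free with average $P\hat\sigma$. Moreover,
$$Q(u)\ge\sum_{i=1}^3\int_{\mathcal O_i}\frac{c_0}3|e(u)|^2-\frac{P|\hat\sigma|}{\theta'}|\partial_iu|^2 .$$
By Lemma 7(b), this is nonnegative for $P=c\,\theta/\Lambda(\theta)$ with $c$ small enough. For $\hat\sigma=-e_3\otimes e_3$, the single prism $\mathcal O_3$ suffices. ∎
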